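\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ov}{\overline}
\newcommand{\cc}{\sigma_\infty}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}

\title{Modularity of residual Galois extensions with few auxiliary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an odd prime $p$ let $\ov\rho$ be an odd extension of two mod $p$ characters of $G_\Q$. We prove that $\ov\rho$ itself, and not just its semisimplification, is the reduction of a lattice attached to a newform of weight two whose level has at most $3d$ auxiliary primes. Here $d$ is the degree of the field of definition of the extension class. In particular three primes suffice for every $\ov\rho$ valued in $\GL_2(\F_p)$, however large its conductor and its Selmer groups. No condition is placed on the characters, so we also settle the case of Wiles's question left open by Fakhruddin, Khare and Patrikis. When $d=1$ and a regularity assumption holds we show that one auxiliary prime is enough, and we give examples proving that this is best possible.
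\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and let $\chi_1,\chi_2:G_\Q\to\ov\F_p^\times$ be characters such that $\chi=\chi_1/\chi_2$ is odd. Consider an extension of Galois modules
$$0\to\ov\F_p(\chi_1)\to\ov\rho\to\ov\F_p(\chi_2)\to0,$$
with prime-to-$p$ conductor $N(\ov\rho)$. We say that $\ov\rho$ \emph{arises from} a newform $f$ if the $p$-adic representation $\rho_f$ has a stable lattice whose reduction is isomorphic to $\ov\rho$. The primes which divide the level of $f$ but not $pN(\ov\rho)$ will be called \emph{auxiliary}. An odd irreducible residual representation needs no auxiliary primes, by the strong form of Serre's conjecture \cite{KW09b}. This article asks how many an extension needs.

Wiles raised the question of whether $\ov\rho$ arises from a newform at all \cite[p.~445]{Wil95}. Hamblen and Ramakrishna \cite{HR08} answered it under several hypotheses. Fakhruddin, Khare and Patrikis \cite{FKP22} removed all of these except $\chi\ne\ov\epsilon^{-1}$, where $\ov\epsilon$ is the mod $p$ cyclotomic character. Both papers add primes until a Selmer group is killed, so the number of primes they use grows with that group. For later developments of this method see \cite{NP26} and \cite{DT26}. Berger and Klosin \cite{BK19} asked what can be done with no auxiliary primes. They gave a lower bound for the number of extensions that are modular in this stronger sense, in terms of the Eisenstein ideal. For the levels of the semisimplification see \cite{BM18}.

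Our main result is a bound which does not involve any Selmer group. Let $d$ be the degree over $\F_p(\chi)$ of the field of definition of the line spanned by the extension class. We show in Theorem \ref{main} that
\begin{center}
\emph{every $\ov\rho$ arises from a newform of weight two and level\\
$p^sN(\ov\rho)q_1\cdots q_k$, with $s\le2$ and $k\le3d$.}
\end{center}
One has $d=1$ if $\ov\rho$ is valued in $\GL_2(\F_p)$, and also for all the representations treated in \cite{HR08}. In these cases three primes suffice. The character $\chi=\ov\epsilon^{-1}$ is allowed, so Wiles's question has a positive answer for all odd $p$.

Under a regularity assumption we obtain the optimal bound. Theorem \ref{one} shows that for $d=1$ a single auxiliary prime is then enough, and that a positive proportion of all primes will do. Theorem \ref{zero} exhibits Selmer groups of arbitrarily large dimension, satisfying the same assumption, in which most lines have no irreducible lift of any weight without an auxiliary prime. Hence not all the extensions considered in \cite{BK19} are modular in the sense of that paper, even if weight and level vary. A different example, modulo $5$, of an extension with no lift of prescribed ramification appears in \cite{Pre26}.

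The proof goes through a result in characteristic zero. After adding at most $d$ primes, $\ov\rho$ lifts to a reducible representation given by Kummer classes of $S$-units in a real abelian field. We show that any such representation is a $p$-adic limit of representations attached to weight two newforms with $2d$ further primes in the level (Theorem \ref{approx}). Near the reducible point the deformation equations become bilinear after a rescaling. Their coefficients resemble the invariants which govern the Eisenstein ideal in \cite{CE05} and \cite{WWE20}. The key point is that one prime lets us prescribe an entire matrix of these coefficients, of any size, whereas it can lower the dimension of a Selmer group only by a bounded amount. The coefficients linking an auxiliary prime with itself cannot be prescribed. We cancel them by a variant of the doubling argument of Khare, Larsen and Ramakrishna \cite{KLR05}.

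We do not know whether the dependence on $d$ is necessary. We do not treat $p=2$, and unlike \cite{BK19} we allow $p$ to divide the level.

The paper is organized as follows. Section \ref{setup} fixes notation and recalls the results we quote. In section \ref{rings} we give a presentation of a graded deformation ring. In section \ref{linking} we identify its bilinear terms and deduce a lifting criterion. The auxiliary primes are chosen in section \ref{choice} and the main theorem is proved in section \ref{modularity}. Section \ref{regular} treats the regular case, and section \ref{example} contains the examples.

\section{Setup}\label{setup}

Throughout $p$ is odd, and representations and cochains are continuous. Put $G=G_\Q$. For a finite set $S$ of primes, $G_S$ is the Galois group of the maximal extension unramified outside $S$ and $\infty$. We write $D_v\supset I_v$ for decomposition and inertia groups and $\Frob_v$ for an arithmetic Frobenius. The cyclotomic character is $\epsilon$, and $\omega$ is the Teichm\"uller lift of $\ov\epsilon$.

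Fix a complex conjugation $\cc$. It splits any $\Z_p[G]$-module as $M=M^+\oplus M^-$. A cocycle is \emph{normalized} if it vanishes at $\cc$; every class has such a representative. A two-dimensional representation is \emph{normalized} if it sends $\cc$ to $\diag(-1,1)$. Over a field, such a representation is absolutely irreducible as soon as neither off-diagonal entry vanishes identically.

\subsection{Modularity}

\begin{thm}[Skinner--Wiles, Pan]\label{SWP}
Let $\psi$ be an even character of $G_S$ of finite order, where $p\in S$, and let $\chi$ be the reduction of $\psi\epsilon$.
\begin{enumerate}
\item Let $\rho:G_S\to\GL_2(\ov\Q_p)$ be irreducible with $\det\rho=\psi\epsilon$ and $\ov\rho^{\rm ss}=\chi\oplus1$. If $\rho|_{D_p}$ has an unramified quotient of rank one, then $\rho\cong\rho_f$ for a newform $f$ of weight two.
\item Suppose $p\ge5$ and $\chi|_{D_p}\ne1$. Consider the pseudocharacters of $G_S$ which lift $\chi+1$, have determinant $\psi\epsilon$, and are sums of two characters on $D_p$. Their universal ring is finite over the Iwasawa algebra parametrizing the restriction to $I_p$ of the character lifting $1$.
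\end{enumerate}
\end{thm}

Part (1) is the main theorem of \cite{SW99} if $\chi|_{D_p}\neq1$, and follows from \cite[Theorem 1.0.2]{Pan22} otherwise. Part (2) is the theorem of \cite[\S5.1]{Pan22}; we need it only in section \ref{regular}. The level of $f$ is the conductor of $\rho_f$, computed at $p$ from the Weil--Deligne representation \cite{Car86,Sai97}.

\subsection{Kummer extensions}\label{kummer}

The following notation is in force until the end of section \ref{choice}. Let $\psi\ne1$ be an even character of finite order. Put $\delta=\psi\epsilon$ and let $\chi$ be its reduction. Let $\Oo_0=\Z_p[\psi]$, with fraction field $E_0$. Let $E/E_0$ be finite, with integers $\Oo$, uniformizer $\varpi$ and residue field $\F$, and put $\Oo_n=\Oo/p^n$. Let $S$ be a finite set of primes containing $p$ and those where $\psi$ ramifies, and set
$$T=\{v\in S:\psi|_{D_v}=1\},\qquad t=\#T.$$
Fix a prime $v_0\notin S$ with $v_0\not\equiv1\pmod p$ and $\psi(v_0)\ne1$. It exists because a group is never the union of two proper subgroups.

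Let $B\cong H^1(G_S,\Oo_0(\delta))$ be the module of normalized cocycles, and let $B_\Oo=B\otimes_{\Oo_0}\Oo$. Each $b\in B_\Oo$ defines a representation
$$\rho_b=\begin{pmatrix}\delta&b\\0&1\end{pmatrix}.$$

\begin{lemma}\label{bounds}
The module $B$ is free of rank $t+1$. There is an $e_0$ such that for all $n$:
\begin{enumerate}
\item $p^{e_0}H^1(G_{S\cup\{v_0\}},\Oo_n(\delta))$ is generated by $t+1$ elements;
\item $p^{e_0}$ kills $H^0(D_v,\Oo_n(\delta^{-1}))$ for $v\in S$, as well as the kernel of the restriction $H^1(G_{S\cup\{v_0\}},\Oo_n(\delta^{-1}))\to H^1(D_p,\Oo_n(\delta^{-1}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cohomology with $\Oo$-coefficients is finitely generated, so it is enough to prove the corresponding statements over $E$. By Kummer theory $H^1(G_S,E(\delta))$ is the $\psi^{-1}$-part of the $S$-units of the real field $\Q(\psi)$, tensored with $E$. Its dimension is $t+1$ by Dirichlet's theorem, and adding $v_0$ does not change it.

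On each $D_v$ the character $\delta^{-1}$ differs from $1$ and $\epsilon$. Hence $H^0(D_v,E(\delta^{-1}))=0$, and $H^1(D_v,E(\delta^{-1}))=0$ for $v\ne p$. So over $E$ the kernel in (2) consists of locally trivial classes. By Poitou--Tate duality it is dual to a subspace of $H^2(G_{S\cup\{v_0\}},E(\psi\epsilon^2))$. This group vanishes by the finiteness of $K_2$ of rings of integers \cite{Gar71,Tat76}.
\end{proof}

\subsection{Classes ramified at one new prime}

For a finite $\Z_p[G]$-module $M$ put $M^*=\Hom(M,\mu_{p^\infty})$. Note that $(M^*)^-$ annihilates $M^-$. Identify $\mu_{p^\infty}$ with $\Q_p/\Z_p$ as a group and write $\langle\ ,\ \rangle_v$ for the local Tate pairing. For $q\ne p$ we normalize a generator $\tau_q$ of the maximal pro-$p$ quotient of $I_q$ so that
\begin{equation}\label{tate}
\langle h,\phi\rangle_q=\phi(\Frob_q)(h(\tau_q))
\end{equation}
whenever $M$ and $\phi\in H^1(D_q,M^*)$ are unramified. The next lemma is a form of an argument used in \cite{KLR05,HR08,FKP22}.

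\begin{lemma}\label{oneprime}
Let $M$ be generated over $\Z_p[G]$ by an element $m$. Let $\Sigma\ni p$ be finite, and let $K/\Q$ be a finite Galois extension unramified outside $\Sigma$ such that $G_K$ acts trivially on $M$ and $M^*$. Let $\sigma\in G$ satisfy $\sigma m=\epsilon(\sigma)m$, and let $y_v\in H^1(D_v,M)$ for $v\in\Sigma$. Assume that
\begin{equation}\label{recip}
\sum_{v\in\Sigma}\langle y_v,\phi\rangle_v+\phi(\sigma)(m)=0
\end{equation}
for all $\phi\in H^1(\Gal(K/\Q),M^*)$. Then for a set of primes $q\notin\Sigma$ of positive density, and suitable choices of $D_q$, we have $\Frob_q=\sigma$ on $K$ and there is a class $h\in H^1(G_{\Sigma\cup\{q\}},M)$ with $h(\tau_q)=m$ and $h|_{D_v}=y_v$ for $v\in\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal H=H^1(G_\Sigma,M^*)$. Map $G_K$ to the dual of $\mathcal H$ by $g\mapsto(\phi\mapsto\phi(g)(m))$. Suppose $\phi$ is killed by the image. Then the $G$-submodule $\phi(G_K)$ annihilates $m$, so it is zero and $\phi$ is inflated from $\Gal(K/\Q)$. The left side of \eqref{recip} is therefore a functional in the image. So for some $g\in G_K$, \eqref{recip} holds on all of $\mathcal H$ with $g\sigma$ in place of $\sigma$.

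Choose $q$ with $\Frob_q=g\sigma$ on a finite Galois extension which contains $K$ and splits $\mathcal H$. Since $\Frob_qm=qm$, there is a local class at $q$ with value $m$ on $\tau_q$. Now apply \eqref{tate} and Poitou--Tate duality \cite[Theorem 2.3.4]{MR04}.
\end{proof}

\section{The rings $R_Q$}\label{rings}

Let $Q$ be a finite set of primes $q\notin S$ with $q\equiv-1\pmod p$ and $\psi(q)=1$. Put $\Sigma=S\cup Q\cup\{v_0\}$. For a complete Noetherian local $\Oo$-algebra $A$ with residue field $\F$, consider the tuples $(\rho,(s_v)_{v\in S\cup Q})$ with $s_v\in\fm_A$ such that:
\begin{itemize}
\item $\rho:G_\Sigma\to\GL_2(A)$ is a normalized lift of $\chi\oplus1$ with determinant $\delta$;
\item for $v\in S$, the group $D_v$ acts on the column vector $(1,s_v)$ by a character $\delta\mu_v$, with $\mu_v$ unramified;
\item for $v\in Q$, it acts on $(s_v,1)$ by an unramified character $\mu_v^{-1}$.
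\end{itemize}
Let $R_Q$ be the ring representing these tuples. Put
$$x_v=\mu_v(\Frob_v)-1,\qquad u_v=\begin{cases}0&v\in T,\\-v^{-1}-1&v\in Q.\end{cases}$$
The equation $x_v=u_v$ says that the stable line and the quotient differ by $\epsilon$, as in a Steinberg representation.

Give degree $0$ to the diagonal entries of $\rho$. Give degree $1$ to the upper right entries and to $s_v$ for $v\in Q$. Give degree $-1$ to the lower left entries and to $s_v$ for $v\in S$. The defining equations are homogeneous, so $R_Q$ is graded, in the sense that its quotients by the powers of the maximal ideal are compatibly graded. This is the grading familiar from generalized matrix algebras \cite{BC09}.

\begin{prop}\label{pres}
There is a graded isomorphism
$$R_Q\cong\Oo[[X_1,\dots,X_{n_+},Y_1,\dots,Y_{n_-}]]\big/\big(F^+,\ F^-,\ (x_v-u_v)H_v\text{ for }v\in T\cup Q\big),$$
with $\deg X_i=1$ and $\deg Y_i=-1$. Here $F^+$ consists of $n_+-t-1$ series of degree $1$, and $F^-$ consists of $n_--\#Q$ series of degree $-1$. Each $x_v$ is represented by a series of degree $0$ without constant term, and $H_v$ has degree $\pm1$. If $\chi\ne\ov\epsilon^{\pm1}$, the same holds with $v_0$ omitted from $\Sigma$.
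\end{prop}

\begin{proof}
We follow the argument of B\"ockle and Kisin \cite[\S4.1]{Kis07}, keeping track of degrees. Let $R$ classify $\rho$ alone, with no local conditions. Let $R^{\rm loc}$ be the completed tensor product over $v\in S\cup Q$ of the rings classifying all lifts of $(\chi\oplus1)|_{D_v}$ of determinant $\delta$. The trace zero adjoint representation is the sum of the $\fg_j=\F(\chi^j)$ for $j=-1,0,1$. In degree $j$ the maps on tangent and obstruction spaces are
$$\theta^1_j:H^1(G_\Sigma,\fg_j)\to\bigoplus_{v\in S\cup Q}Z^1(D_v,\fg_j),\qquad
\theta^2_j:H^2(G_\Sigma,\fg_j)\to\bigoplus_{v\in S\cup Q}H^2(D_v,\fg_j).$$

Write $R=P/J$, where $P$ is a power series ring over $R^{\rm loc}$ with $\dim\ker\theta^1_j$ variables of degree $j$. A functional on the degree $j$ part of $J/\fm_PJ$ defines a graded small extension of $R$. Lift the entries of $\rho$ to it homogeneously. This shows that the obstruction to lifting $\rho$ lies in $\ker\theta^2_j$, and is zero if $|j|>1$. If the obstruction vanishes then the extension splits, and the functional comes from a tangent vector of $P$ modulo those of $R$, that is, from $\coker\theta^1_j$. So $J$ is generated in degrees $j=-1,0,1$, by at most $\dim\coker\theta_j^1+\dim\ker\theta_j^2$ elements of degree $j$. We add zero relations to make this an equality.

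By Poitou--Tate duality $\theta_j^2$ is surjective, because $v_0$ is left out of the sum. If $\chi\ne\ov\epsilon^{\pm1}$ it is surjective without $v_0$, since then $H^0(G,\fg_j^*)=0$. The Euler characteristic formulas give
$$h^1(G_\Sigma,\fg_j)-h^2(G_\Sigma,\fg_j)=1,\qquad
\dim Z^1(D_v,\fg_j)-h^2(D_v,\fg_j)=\begin{cases}1&v\ne p,\\2&v=p.\end{cases}$$
Hence in each of the three degrees the number of variables minus the number of relations of $R$ over $R^{\rm loc}$ is $-\#(S\cup Q)$.

We obtain $R_Q$ by base change to the local rings which also classify $s_v$. For $v\in S$ a point of such a ring consists of $s_v$, $x_v$ and a cocycle in $Z^1(D_v,\fm_A(\delta\mu_v^2))$. These cocycles are computed by a minimal complex of free $\Oo[[x_v]]$-modules with two terms, of ranks $\dim Z^1(D_v,\fg_1)$ and $h^2(D_v,\fg_1)$. So variables minus relations is $1$ in each degree, except that it is $2$ in degree $1$ for $v=p$. For $v\in Q$ the same description applies, with $\delta^{-1}\mu_v^{-2}$ and with opposite degrees.

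If $v\in T\cup Q$ there is exactly one local relation. It is divisible by $x_v-u_v$, because $H^2(D_v,\Oo(\epsilon))\cong\Oo$. Set these relations aside. For those remaining, variables minus relations is $t+1$ in degree $1$, zero in degree $0$, and $\#Q$ in degree $-1$.

A tangent vector of $R_Q$ of degree $0$ is a homomorphism $G\to\F$ unramified outside $v_0$, hence is zero. So the relations of degree $0$ eliminate the variables of degree $0$. Finally $X=Y=0$ is the point $\delta\oplus1$, at which $x_v=0$.
\end{proof}

By homogeneity we can write
\begin{equation}\label{expand}
F^+=A^+X+\cdots,\qquad F^-=A^-Y+\cdots,\qquad x_v=\Psi_v(X,Y)+\cdots,
\end{equation}
with matrices $A^\pm$ and bilinear forms $\Psi_v$ over $\Oo$. The omitted terms lie in the ideal $(X)^2(Y)$ for $F^+$, and in $(X)(Y)^2$ for $F^-$ and $x_v$.

\section{Linking forms and irreducible lifts}\label{linking}

Let $B^\vee=\Hom_{\Oo_0}(B,\Oo_0)$ and let ${\rm ev}_g\in B^\vee$ be evaluation at $g$. Let $G_S$ act on $M=B^\vee\oplus\Oo_0$ by
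$$g(\lambda,y)=\big(\lambda+\delta(g)^{-1}y\,{\rm ev}_g,\ \delta(g)^{-1}y\big).$$
Then $M^+=B^\vee$, and $m=(0,1)$ lies in $M^-$. The element $m$ generates $M$ over $\Z_p[G]$. Indeed, projecting to $M^-$ shows that the submodule it generates contains $\Oo_0m$. It then contains the $\Oo_0$-span of the ${\rm ev}_g$. This span is $B^\vee$, because a cocycle whose values are divisible by a uniformizer is itself divisible.

Put $M_n=M/p^n$ and let $K_n$ be the field cut out by $M_n$, $\psi$ and $\mu_{p^n}$. For $\lambda\in B^\vee/p^n$ let $[\lambda]\in H^1(D_v,M_n)$ be the class of the unramified homomorphism $\Frob_v\mapsto\lambda$.

\begin{definition}
An \emph{$n$-prime} is a prime $q\notin S$, together with a choice of $D_q$ for which $\Frob_q=\cc$ on $K_n$, a class $h_q\in H^1(G_{S\cup\{q\}},M_n)$, and elements $L_v(q)\in B^\vee/p^n$ for $v\in T$, such that
$$h_q(\tau_q)=m,\qquad h_q|_{D_v}=[L_v(q)]\ \ (v\in T),\qquad h_q|_{D_v}=0\ \ (v\in S\setminus T).$$
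For $n$-primes $v$ and $q$, possibly equal, let $L_v(q)$ be the $B^\vee$-component of $h_q(\Frob_v)$. The \emph{linking form} of a finite set $Q$ of $n$-primes is
$$\Phi:B_\Oo\times\Oo^Q\to\Oo_n^{T\cup Q},\qquad\Phi_v(b,z)=\sum_{q\in Q}z_qL_v(q)(b).$$
\end{definition}

\begin{prop}\label{smooth}
Given $e,\nu\geq1$, the following holds for all sufficiently large $n$. Let $Q$ be any finite set of $n$-primes. Let $b\in B_\Oo$ and $z\in\Oo^Q$ be non-zero modulo $\varpi$, and let $0\ne u\in p^n\Oo$ divide every $u_q$. Suppose that
\begin{enumerate}
\item $\Phi_v(b,z)\equiv u_v/u\pmod{p^n}$ for all $v\in T\cup Q$;
\item the image of $(b',z')\mapsto\Phi(b',z)+\Phi(b,z')$ contains $p^e\Oo_n^{T\cup Q}$.
\end{enumerate}
Then there is an absolutely irreducible $\rho:G_{S\cup Q}\to\GL_2(\Oo)$ of determinant $\delta$ such that $\rho\equiv\rho_b\pmod{p^\nu}$ and $\rho|_{D_v}$ has an unramified quotient of rank one for each $v\in S\cup Q$.
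\end{prop}

\begin{proof}
\emph{Step 1: the bilinear terms.} For now let $b$ and $z$ be arbitrary. Represent each $h_q$ by a normalized cocycle, evaluate its first component at $b$, and sum with weights $z_q$. This gives a cocycle $(a,c)$ valued in $\Oo_n^2$, where $G$ acts by $\delta^{-1}\rho_b$. The cocycle identities say precisely that
$$\begin{pmatrix}\delta(1+a\beta\gamma)&b\beta\\ \delta c\gamma&1+(bc-a)\beta\gamma\end{pmatrix}$$
is a representation over $\Oo_n[\beta,\gamma]/(\beta^2,\gamma^2)$. Its determinant is $\delta$.

For $v\in S$ we have $(a,c)=(\alpha+\delta^{-1}by,\ (\delta^{-1}-1)y)$ on $D_v$. Here $y\in\Oo_n$ can be chosen linearly in $z$, and $\alpha$ is an unramified homomorphism, with $\alpha(\Frob_v)=\Phi_v(b,z)$ if $v\in T$. Then $D_v$ acts on $(1,-y\gamma)$ by $\delta(1+\alpha\beta\gamma)$. For $v\in Q$ the cocycle $b$ vanishes on $D_v$ modulo $p^n$. So $a|_{D_v}$ is a homomorphism, unramified as $v\not\equiv1\pmod p$, and $D_v$ acts on $(0,1)$ by $1-a\beta\gamma$.

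We thus get a graded point $X=\xi(b)\beta$, $Y=\eta(z)\gamma$ of $R_Q$, with $\xi$ and $\eta$ linear. By \eqref{expand},
\begin{equation}\label{match}
A^+\xi(b)=0,\qquad A^-\eta(z)=0,\qquad\Psi_v(\xi(b),\eta(z))=\Phi_v(b,z)\qquad\text{in }\Oo_n.
\end{equation}

\emph{Step 2: the linear terms.} All $u_v$ vanish in $\Oo_n$. So the kernel of $A^+$ over $\Oo_n$ is the module of graded points of $R_Q$ over $\Oo_n[\beta]/(\beta^2)$. Such a point is a normalized cocycle in $\Oo_n(\delta)$ with a trivialization at each $q\in Q$. The trivializations are unique since $\chi(q)=-1$. Hence this kernel embeds in $H^1(G_{S\cup\{v_0\}},\Oo_n(\delta))$.

Likewise the kernel of $A^-$ consists of normalized cocycles $c$ in $\Oo_n(\delta^{-1})$ with a trivialization at each $v\in S$. By Lemma \ref{bounds}, the kernel of its map to $\Oo_n^Q$ given by the $c(\tau_q)$ is killed by $p^{2e_0}$.

So $p^{2e_0}\ker A^+$ and $p^{2e_0}\ker A^-$ are generated by $t+1$ and $\#Q$ elements respectively. For each matrix this is the number of columns minus the number of rows. If $n>2e_0$, the Smith normal form now shows that $p^{2e_0}$ kills the cokernels of $A^\pm$ over $\Oo$. This bound does not depend on $Q$.

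\emph{Step 3: rescaling.} Consider the system
$$\Theta(X,Y)=\Big(F^+(X,uY),\ \ u^{-1}F^-(X,uY),\ \ \big(u^{-1}(x_v(X,uY)-u_v)\big)_{v\in T\cup Q}\Big).$$
By homogeneity its coefficients lie in $\Oo$ and tend to zero, and
$$\Theta\equiv\big(A^+X,\ A^-Y,\ (\Psi_v(X,Y)-u_v/u)_v\big)\pmod{p^n}.$$
Take a lift of $(\xi(b),\eta(z))$ to $\Oo$. By (1) and \eqref{match}, $\Theta$ vanishes there modulo $p^n$. By (2), \eqref{match} and Step 2, the cokernel of its Jacobian modulo $p^n$ is killed by $p^{e_1}$, where $e_1=e+2e_0$. If $n>2e_1$, Hensel's lemma gives a zero $(X,Y)$ of $\Theta$ congruent to $(\xi(b),\eta(z))$ modulo $p^{n-e_1}$.

The point $(pX,p^{-1}uY)$ has coordinates in $\fm_\Oo$ and satisfies the relations of $R_Q$. Conjugate the resulting representation by $\diag(p^{-1},1)$ and call it $\rho$. Its entries are those of the universal representation evaluated at $(X,uY)$. Thus $\rho$ is integral, $\rho\equiv\rho_b\pmod{p^{n-e_1}}$, and $\rho$ has the required unramified quotients. The lower left entry of $\rho(\tau_q)$ is congruent to $uz_q$ modulo $up^{n-e_1}$. Since some $z_q$ is a unit, $\rho$ is absolutely irreducible.

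It remains to see that $\rho$ is unramified at $v_0$. The eigenvalues of inertia at $v_0$ are roots of unity congruent to $1$ modulo $p$, so inertia acts unipotently. If it acted non-trivially, the eigenvalues of $\Frob_{v_0}$ would have ratio $v_0^{\pm1}$. For $\rho_b$ the ratio is $\psi(v_0)v_0\ne v_0^{\pm1}$, so this is impossible for large $n$.
\end{proof}

\section{Choice of the auxiliary primes}\label{choice}

\begin{lemma}\label{loss}
There is an $r$ such that, for all $n'\ge n$, the groups $\Hom_G(M_n,M_n^*)$ and $H^1(\Gal(K_n(\mu_{p^{n'}})/\Q),M_n^*)$ are killed by $p^r$. If $\chi\ne\ov\epsilon^{\pm1}$ one can take $r=0$.
\end{lemma}

\begin{proof}
Say that a module has type $\theta:G\to\Oo_0^\times$ if it is a $G$-stable subgroup of an $\Oo_0$-module on which $G$ acts by $\theta$. If $\theta_1$ and $\theta_2$ are not conjugate over $\Q_p$, the sum of their kernels in $\Z_p[G]$ contains a power of $p$. That power kills every $G$-map from type $\theta_1$ to type $\theta_2$. It can be taken to be $1$ if the reductions are not conjugate over $\F_p$.

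The module $M_n$ has two graded pieces, of types $1$ and $\delta^{-1}$. Those of $M_n^*$ have types $\epsilon$ and $\delta\epsilon$. The Galois group of $K_n(\mu_{p^{n'}})$ over $\Q(\psi,\mu_{p^{n'}})$ has type $\delta$. As $\psi\ne1$, none of $1,\delta^{\pm1}$ is conjugate to $\epsilon$ or $\delta\epsilon$. If $\chi\ne\ov\epsilon^{\pm1}$ the same holds for the reductions, since $\chi$ is odd and $\chi\ov\epsilon$ is even. Finally, the cohomology of the abelian group $\Gal(\Q(\psi,\mu_{p^{n'}})/\Q)$ in a graded piece of $M_n^*$ of type $\theta$ is killed by every $\theta(g)-1$. Inflation--restriction completes the proof.
\end{proof}

The next result produces two blocks of primes with the same unknown linking matrix $\Lambda$. The linking between the blocks can be prescribed in terms of $\Lambda$.

\begin{prop}\label{double}
Let $d\geq1$ and $n'\ge n$. Let $g\in G_{K_n}$ and $\sigma=g^{p^r}\cc$. Let $\lambda_{vj}\in p^rB^\vee$ for $v\in T$ and $1\le j\le d$. For each $d\times d$ matrix $\Lambda$ over $B^\vee/p^n$ choose a $d\times d$ matrix $\Omega^\Lambda$ over $p^rB^\vee$. Then there exist a matrix $\Lambda$ and distinct $n$-primes $q_1,\dots,q_d,q_1',\dots,q_d'$, congruent to $\epsilon(\sigma)$ modulo $p^{n'}$ and outside any given finite set, such that
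\begin{gather*}
L_v(q_j)=L_v(q_j')=\lambda_{vj}\quad(v\in T),\\
L_{q_i}(q_j)=L_{q_i'}(q_j')=\Lambda_{ij},\qquad
L_{q_i}(q_j')=L_{q_i'}(q_j)=\Omega^\Lambda_{ij}-\Lambda_{ij}.
\end{gather*}
\end{prop}

\begin{proof}
Put $K=K_n(\mu_{p^{n'}})$. Call a \emph{block} a $d$-tuple of distinct $n$-primes $q_j$ with $\Frob_{q_j}=\sigma$ on $K$ and $L_v(q_j)=\lambda_{vj}$ for $v\in T$. Lemma \ref{oneprime} gives blocks avoiding any finite set. Indeed, let $\phi\in H^1(\Gal(K/\Q),M_n^*)$ be normalized. By Lemma \ref{loss} it pairs to zero with $[\lambda_{vj}]$, and $\phi(\sigma)=p^r\phi(g)=0$. So \eqref{recip} holds.

Let $\mathcal S$ be the set of matrices $(L_{q_i}(q_j))$ which occur for blocks avoiding arbitrarily large finite sets. There are finitely many matrices, so every block avoiding a certain finite set has its matrix in $\mathcal S$. Choose pairwise disjoint blocks $(q_i^\Lambda)_i$ with matrix $\Lambda$, one for each $\Lambda\in\mathcal S$, outside the given finite set. Write $h_i^\Lambda$ for their classes and $C^\Lambda=\Omega^\Lambda-\Lambda$. We shall construct one more block $(q_j')$, avoiding any finite set, with
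\begin{equation}\label{cross}
L_{q_i^\Lambda}(q_j')=C^\Lambda_{ij},\qquad L_{q_j'}(q_i^\Lambda)=C^\Lambda_{ji}\qquad\text{for all }\Lambda\in\mathcal S.
\end{equation}
Its own matrix is then some $\Lambda\in\mathcal S$, and we finish by taking $q_i=q_i^\Lambda$.

Let $K'/K$ be cut out by all the $h_i^\Lambda$. They identify $\Gal(K'/K)$ with a product of copies of $M_n$, because inertia at $q_i^\Lambda$ gives the generator $m$ in one factor and $0$ in the others. Fix $j$. We can choose $\sigma_j\in G_K\sigma$ such that $h_i^\Lambda(\sigma_j)$ has $B^\vee$-component $C^\Lambda_{ji}$ for all $i$ and $\Lambda$. Apply Lemma \ref{oneprime} to $K'$ and $\sigma_j$, with the same local classes at $S$ as before and with $[C^\Lambda_{ij}]$ at $q_i^\Lambda$. This gives \eqref{cross}, provided that \eqref{recip} holds.

By inflation--restriction, $H^1(\Gal(K'/\Q),M_n^*)$ is generated by classes inflated from $K$ and classes $\pi h_i^\Lambda$ with $\pi\in\Hom_G(M_n,M_n^*)$. For the former, \eqref{recip} holds as above. For the latter, drop the superscript $\Lambda$ and recall that $p^r\pi=0$. The terms at $S$ and the terms involving $\Omega$ vanish. So do the terms at primes where both classes are unramified. What remains, up to sign, is the condition
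$$\langle[\Lambda_{ij}],\pi h_i\rangle_{q_i}+\pi(\Lambda_{ji})(m)=0.$$
This is the global reciprocity law for the classes $h_j$ and $\pi h_i$. For $i\ne j$ the two terms are their local pairings at $q_i$ and $q_j$, by \eqref{tate}. For $i=j$ write $h_i|_{D_{q_i}}=[\Lambda_{ii}]+k$, with $k$ valued in $M_n^-$. Then $\langle k,\pi k\rangle_{q_i}=0$ because $(M_n^*)^-$ annihilates $M_n^-$, and $\langle k,\pi[\Lambda_{ii}]\rangle_{q_i}=\pi(\Lambda_{ii})(m)$. So the two terms add up to $\langle h_i,\pi h_i\rangle_{q_i}$.
\end{proof}

\begin{lemma}\label{forms}
Let $d=[E:E_0]$ and suppose that the ratios of the coordinates of $b\in B_\Oo$ generate $E$ over $E_0$. Let the entries of $z\in\Oo^d$ form an $\Oo_0$-basis of $\Oo$. There are $\Oo_0$-bilinear forms $\lambda_v$ $(v\in T)$ and $\Omega_1,\dots,\Omega_d$ on $B\times\Oo_0^d$, all divisible by $p^r$, such that:
\begin{enumerate}
\item $\lambda_v(b,z)=0$, and the $\Omega_i(b,z)$ have a common value $w\ne0$;
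\item the linear forms $\Omega_i(b,\cdot)$ are independent over $E$;
\item the differentials of all $t+d$ forms at $(b,z)$ are independent over $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the space of $E_0$-bilinear forms vanishing at $(b,z)$. Over $\ov E$ its annihilator is spanned by the tensors $b^\iota\otimes z^\iota$, where $\iota$ runs over the $E_0$-embeddings of $E$. Suppose $(b',z')$ is killed by the differentials of all forms in $I$. Then $b'\otimes z+b\otimes z'$ lies in this span. The $z^\iota$ form a basis of $\ov E^d$, and $b^\iota$ is not proportional to $b$ for $\iota\ne1$. Expanding $z'$ in this basis shows that $z'\in Ez$, and then that $b'\in Eb$.

So these differentials span the annihilator of $Eb\oplus Ez$, which has dimension $t+d-1$. Choose $\omega_2,\dots,\omega_d\in I$ with the $\omega_i(b,\cdot)$ independent. Complete their differentials to a basis using forms $\lambda_v\in I$. Take any $\Omega_1\notin I$, put $\Omega_i=\Omega_1+\omega_i$, and multiply everything by a large power of $p$.
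\end{proof}

\begin{thm}\label{approx}
Let $b\in B_\Oo$ be non-zero modulo $\varpi$ and let $\nu\ge1$. There exist a set $Q$ of at most $2[E:E_0]$ primes, outside any given finite set, and a representation $\rho:G_{S\cup Q}\to\GL_2(\Oo)$ attached to a newform of weight two, such that $\rho\equiv\rho_b\pmod{p^\nu}$. It has determinant $\delta$, and an unramified quotient of rank one at every $v\in S\cup Q$.
\end{thm}

\begin{proof}
After scaling $b$ by a unit and shrinking $E$ we may apply Lemma \ref{forms}. View $\lambda=(\lambda_{vj})$ and $\Omega=(\Omega_{ij})$ as matrices over $B^\vee$, so that $\det\Omega(b)\ne0$.

Lift each $d\times d$ matrix $\Lambda$ over $B^\vee/p^n$ to $B^\vee$, and consider the polynomial $\det(2\Lambda(b)-\vartheta\,\Omega(b))$ in $\vartheta$. Its $d$th difference with step $p$ is $\pm d!\,p^d\det\Omega(b)$. So its value at some $\vartheta_\Lambda\in\{1,1+p,\dots,1+dp\}$ divides this number, which is independent of $\Lambda$ and $n$. Put $\Omega^\Lambda=\vartheta_\Lambda\Omega$.

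Let $Q$ and $\Lambda$ be given by Proposition \ref{double}, for $n$, $g$ and $n'$ to be chosen below, and put $\vartheta=\vartheta_\Lambda$. Write elements of $\Oo^Q$ as $(z_1,z_2)$ according to the two blocks, and put $z_\pm=z_1\pm z_2$. Take also the sum and the difference of the two blocks of components of $\Phi$. The linking form becomes
$$\big(\lambda(b)z_+,\quad\vartheta\,\Omega(b)z_+,\quad(2\Lambda(b)-\vartheta\,\Omega(b))z_-\big).$$
At $z_1=z_2=z/\vartheta$ its differential is block diagonal. Up to units, the first block is the differential in Lemma \ref{forms}(3). The second block is $2\Lambda(b)-\vartheta\,\Omega(b)$. Hence condition (2) of Proposition \ref{smooth} holds with an $e$ independent of $n$, $g$, $n'$ and $Q$. Fix $n$ large enough for this $e$ and $\nu$.

At the same point $\Phi_v=0$ for $v\in T$ and $\Phi_q=w$ for $q\in Q$. Choose $g$ such that $u_0=-\epsilon(\sigma)^{-1}-1$ is non-zero and divisible by $p^nw$. Choose $n'$ with $p^{n'}\in p^nu_0\Z_p$, and put $u=u_0/w$. Then $u_q/u\equiv w\pmod{p^n}$ for all $q\in Q$, which is condition (1). Now apply Proposition \ref{smooth} and Theorem \ref{SWP}(1).
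\end{proof}

\section{Modularity of residual extensions}\label{modularity}

Let $\ov\rho:G\to\GL_2(\ov\F_p)$ be odd and reducible. Write
$$\ov\rho\cong\chi_2\otimes\ov\rho_1,\qquad\ov\rho_1=\begin{pmatrix}\chi&\ov b\\0&1\end{pmatrix}.$$
Let $S_0$ consist of $p$ and the primes where $\ov\rho_1$ ramifies, and put $\F_0=\F_p(\chi)$. If $\ov\rho$ is non-split, let $d$ be the degree over $\F_0$ of the field of definition of the line spanned by $\ov b$ in $H^1(G_{S_0},\F_0(\chi))\otimes\ov\F_p$. If it is split, put $d=1$. When $\ov\rho$ is valued in $\GL_2(\F)$ we have $d\le[\F:\F_0]$.

\begin{lemma}\label{redlift}
Let $\ov\rho$ be non-split. There exist $\psi$, $S\supset S_0$ and $E$ as in section \ref{kummer}, with $[E:E_0]=d$, and $b\in B_\Oo$ such that $\rho_b$ lifts $\ov\rho_1$. The set $S\setminus S_0$ has at most $d$ elements and avoids any given finite set. Moreover:
\begin{enumerate}
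\item if $\chi\ne\ov\epsilon$, then $\psi$ is the Teichm\"uller lift of $\chi\ov\epsilon^{-1}$, and one can take $S=S_0$ when the class number of $\Q(\psi)$ is prime to $p$;
\item if $\chi=\ov\epsilon$, then $S=S_0\cup\{q_0\}$ and $\psi$ has order $p$ and conductor $q_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
After scaling, $\ov b$ is a combination of $d$ classes in $H^1(G_{S_0},\F_0(\chi))$, with coefficients in the extension of $\F_0$ of degree $d$. Taking $E/E_0$ unramified, it is enough to lift these $d$ classes to $B$. For any $\psi$ put $F=\Q(\psi)$. Kummer theory, Shapiro's lemma and the map $\psi:\Z_p[\Gal(F/\Q)]\to\Oo_0$ give a homomorphism $\kappa:F^\times\to H^1(G,\Oo_0(\delta))$ which sends $S$-units into $B$.

In case (1), $\Oo_0$ is a direct summand of the group ring. So each class in $H^1(G_{S_0},\F_0(\chi))$ is the reduction of some $\kappa(\alpha)$, where $(\alpha)=\mathfrak a^p$ away from $S_0$. Multiplying $\alpha$ by a $p$th power, we may take $\mathfrak a$ to be any prime in its ideal class. This costs one rational prime for each class. If the class number is prime to $p$ we may take $\mathfrak a=(1)$.

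In case (2), $H^1(G_{S_0},\F_p(\chi))$ is spanned by the Kummer classes of the primes $\ell\in S_0$. Choose $q_0$ split in the field obtained by adjoining $\mu_p$ and all the $\ell^{1/p}$. Then every $\ell\in S_0$ splits in $F$. The class number $h$ of $F$ is prime to $p$, as only one prime ramifies \cite[Theorem 10.4]{Was97}. So $\pm\ell^h$ is the norm of an $S$-unit $\alpha$ of $F$. The reduction of $\kappa(\alpha)$ is the Kummer class of this norm.
\end{proof}

\begin{thm}\label{main}
Let $p$ be odd and let $\ov\rho:G_\Q\to\GL_2(\ov\F_p)$ be odd and reducible. Then $\ov\rho$ arises from a newform of weight two and level $p^sN(\ov\rho)q_1\cdots q_k$, where $s\le2$, the $q_i$ are distinct primes not dividing $pN(\ov\rho)$, and $k\le3d$. If $\chi\ne\ov\epsilon$ and the real field $\Q(\chi\ov\epsilon^{-1})$ has class number prime to $p$, one can take $k\le2d$.
\end{thm}

\begin{proof}
Suppose first that $\ov\rho$ is non-split. Apply Lemma \ref{redlift} and then Theorem \ref{approx} with $\nu=2$, choosing all new primes prime to $N(\ov\rho)$. We get a modular lift $\rho$ of $\ov\rho_1$ with the stated number of new primes. Its twist by the Teichm\"uller lift $\tilde\chi_2$ lifts $\ov\rho$. It remains to find the conductor.

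At a new prime $\rho$ has an unramified quotient, $\psi$ is at most tamely ramified, and $\chi_2$ is unramified. So the exponent there is at most one.

Let $\ell\in S_0\setminus\{p\}$. If $\chi$ ramifies at $\ell$, then $\rho|_{I_\ell}\cong\psi\oplus1$ and $\ov\rho_1|_{I_\ell}\cong\chi\oplus1$, with $\psi$ of order prime to $p$. Otherwise $I_\ell$ acts unipotently and non-trivially in both $\rho$ and $\ov\rho_1$. In either case $\tilde\chi_2\otimes\rho$ and $\ov\rho$ have the same conductor at $\ell$. The same holds at the primes where $\rho$ is unramified. At $p$ both $\psi$ and $\tilde\chi_2$ are tame, so $s\le2$.

If $\ov\rho$ is split, choose a non-zero class in $H^1(G_{S_0},\F_0(\chi))$, which exists by the Euler characteristic formula. The corresponding non-split extension has the same conductor and has $d=1$. Apply the above to it and conjugate $\rho$ by $\diag(p,1)$. Since $\nu=2$, the result is integral and has split reduction.
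\end{proof}

\section{The regular case}\label{regular}

We keep the notation of section \ref{modularity}. When the matrices $A^\pm$ are surjective, the second block of primes can be replaced by a finiteness theorem, in the spirit of \cite{KW09a}.

\begin{thm}\label{one}
Let $p\ge5$ and let $\ov\rho$ be non-split with $d=1$. Suppose that $\chi\ne\ov\epsilon^{\pm1}$, that $\chi|_{D_v}\ne1$ for all $v\in S_0$, and that the class number of $\Q(\chi,\mu_p)$ is prime to $p$. Then, for a set of primes $q$ of positive density, $\ov\rho$ arises from a newform of weight two and level $p^sN(\ov\rho)q$ with $s\le2$.
\end{thm}

\begin{proof}
The degree of $\Q(\chi,\mu_p)$ is prime to $p$, so its subfields also have class number prime to $p$. Apply Lemma \ref{redlift} with $S=S_0$ and $\Oo=\Oo_0$. Its proof shows that $B/p=H^1(G_S,\F(\chi))$. Let $(\lambda_v)_{v\in T}$ be a basis of the annihilator of $b$ in $B^\vee$. Lemma \ref{oneprime} and Lemma \ref{loss}, with $r=0$, give a set of positive density of $1$-primes $q$ with $L_v(q)=\lambda_v$. Take $Q=\{q\}$ and form $R_Q$ without $v_0$.

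We use Steps 1 and 2 of the proof of Proposition \ref{smooth}, with $n=1$. Modulo $p$ the kernel of $A^+$ embeds in $B/p$. The kernel of $A^-$ embeds in $\F$ by $c\mapsto c(\tau_q)$, because $H^0(D_v,\F(\chi^{-1}))=0$ for $v\in S$ and there are no non-zero everywhere unramified classes. So $A^\pm$ are surjective. Eliminating variables, we may assume that $n_+=t+1$, that $n_-=1$, and that there are no relations $F^\pm$. Then $\xi$ and $\eta$ are isomorphisms modulo $p$.

Each $x_v$ is now a power series in the $t+1$ products $Z_i=X_iY$. By \eqref{match}, the linear terms of the $x_v$ with $v\in T$ are independent modulo $p$, and their common kernel is spanned by $\xi(b)$. By the implicit function theorem these $x_v$ vanish on a formal curve $Z=sU(s)$, where $U\in\Oo[[s]]^{t+1}$ and $U(0)\equiv\xi(b)$. Substitute $X=yU(y^2)$ and $Y=y$, and let $P(y)\in\Oo[[y]]$ be the resulting value of $x_q-u_q$. We obtain a homomorphism
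$$R_Q\to\Oo[[y]]/(P),\qquad P(0)=-u_q\in p\Oo\setminus\{0\}.$$
Under this substitution the off-diagonal entries $\rho_{12}$ and $\rho_{21}$ are divisible by $y$. Moreover $\rho_{12}/y\equiv\ov b$ modulo $(p,y)$, and $\rho_{21}(\tau_q)/y$ is a unit.

Suppose that $P\equiv0\pmod p$. We then get a representation $\rho$ over $\F[[y]]$ with determinant $\chi$ and with an unramified quotient at $p$ lifting $1$. By Theorem \ref{SWP}(2) its traces generate a finite ring, so they lie in $\F$. Hence so do
$$\rho_{11}(g)=\tfrac12\big(\tr\rho(g)-\tr\rho(\cc g)\big)\quad\text{and}\quad
\rho_{12}(g)\rho_{21}(g')=\rho_{11}(gg')-\rho_{11}(g)\rho_{11}(g').$$
But some such product is $y^2$ times a unit, a contradiction.

So $P\not\equiv0\pmod p$. By Weierstrass preparation $P$ has a root $y\ne0$ in the maximal ideal of $\ov\Z_p$. Specialize at this root and conjugate by $\diag(y^{-1},1)$. The result is an irreducible lift of $\ov\rho_1$, ramified at $q$. It is modular by Theorem \ref{SWP}(1), and the level is computed as in Theorem \ref{main}.
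\end{proof}

\section{Examples}\label{example}

We finish by showing that the prime in Theorem \ref{one} cannot be omitted. Let $p$ be regular and let $\chi=\ov\epsilon^{\,j}$, where $j$ is odd and $2<\gcd(j-1,p-1)<p-1$. One may take $p=13$ and $j=5$. There are then elements $g$ with $\chi(g)=\ov\epsilon(g)\ne\pm1$. We have $\chi\ne\ov\epsilon^{\pm1}$ and $\chi^2\ne1$.

\begin{thm}\label{zero}
For every $t\ge2$ there exist a set $\Sigma=\{p,\ell_1,\dots,\ell_t\}$, with $\chi(\ell_i)\equiv\ell_i\not\equiv\pm1\pmod p$, and a two-dimensional subspace $W$ of the $(t+1)$-dimensional space $H^1(G_\Sigma,\ov\F_p(\chi))$, with the following property. If $\ov b\notin W$ is ramified at every $\ell_i$, then $\left(\begin{smallmatrix}\chi&\ov b\\0&1\end{smallmatrix}\right)$ has no irreducible lift to characteristic zero unramified outside $\Sigma$.
\end{thm}

\begin{proof}
By regularity $H^2(G_{\{p\}},\F_p(\ov\epsilon^{\,i}))=0$ for all $i$. So $H^1(G_{\{p\}},\F_p(\chi))$ and $H^1(G_{\{p\}},\F_p(\chi^{-1}))$ are lines, spanned by normalized cocycles $b_0$ and $c$. By the localization sequence, allowing ramification at a prime $\ell_i$ as in the statement adds one class $b_i$ for $\chi$. It adds no cohomology for $\chi^{-1}$ or for the trivial character. In particular $H^2$ with trivial coefficients remains zero. So for each $b_i$ there is an $\F_p$-valued cochain $a_i$, on the same Galois group, with
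\begin{equation}\label{heis}
a_i(gg')=a_i(g)+a_i(g')+\chi(g)^{-1}b_i(g)c(g').
\end{equation}
When $\chi(g)\neq1$ define a linear form $L_g$ by
$$L_g(b_i)=a_i(g)+\frac{b_i(g)c(g)}{\chi(g)-1}.$$

Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension. Fix $\sigma\in G$ which generates $\Gamma$ and has $\chi(\sigma)=\ov\epsilon(\sigma)\ne\pm1$. Suppose that $\ell_1,\dots,\ell_{i-1}$ have been chosen. Since $\chi\ne\chi^{-1}$, the map $(b_0,\dots,b_{i-1},c):G_{\Q(\mu_p)}\to\F_p^{i+1}$ is onto. Multiplying $\sigma$ by the commutator of $g,g'\in G_{\Q(\mu_p)}$ changes $L_\sigma(b_k)$ by $b_k(g)c(g')-b_k(g')c(g)$. So Chebotarev's theorem gives a prime $\ell_i$ with a Frobenius element $g_i$ which agrees with $\sigma$ on $\mu_{p^2}$ and satisfies
$$L_{g_i}(b_{i-1})=1,\qquad L_{g_i}(b_k)=0\quad(k<i-1).$$
The forms $L_{g_1},\dots,L_{g_t}$ are independent. Let $W$ be the subspace on which they all agree.

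Let $\rho=(\rho_{kl})$ be an irreducible lift over some $\Oo$, unramified outside $\Sigma$, where $\ov b=\sum\beta_kb_k$ ramifies at every $\ell_i$. We may assume that $\rho$ is normalized and, after a twist, that $\det\rho=\omega^j$. Let $\gamma\ne0$ generate the ideal of values of $\rho_{21}$. Then $\chi^{-1}\rho_{21}/\gamma$ modulo $\varpi$ is a non-zero normalized cocycle. After rescaling $\gamma$ it equals $c$.

Modulo $\gamma$ the entry $\rho_{11}$ is a character. The maximal abelian pro-$p$ quotient of $G_\Sigma$ is $\Gamma\cong\Z_p$. So $\rho_{11}=\omega^j\theta(1+\gamma a)$ for a character $\theta:\Gamma\to1+\varpi\Oo$ and an $\Oo$-valued function $a$. Modulo $\varpi$ the function $a$ satisfies \eqref{heis} for $\ov b$, so it differs from $\sum\beta_ka_k$ by a homomorphism. We absorb this homomorphism into $\theta$.

The eigenvalue of $\rho(g_i)$ lifting $\chi(g_i)$ is $\rho_{11}+\rho_{12}\rho_{21}/(\rho_{11}-\rho_{22})$ modulo $\gamma^2$. Its ratio to the other eigenvalue is therefore
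$$(\omega\theta^2)(g_i)\big(1+2\gamma L_{g_i}(\ov b)\big)\pmod{\varpi\gamma}.$$
The eigenvalues of $\rho(\tau_{\ell_i})$ are congruent to $1$ and have order dividing $\ell_i^2-1$, so they equal $1$. Thus $\rho(\tau_{\ell_i})$ is unipotent and non-trivial, which forces the ratio above to be $\ell_i$. The character $\theta'=\omega\epsilon^{-1}\theta^2$ of $\Gamma$ then satisfies
$$\theta'(g_i)\equiv1-2\gamma L_{g_i}(\ov b)\pmod{\varpi\gamma}.$$
As $g_1$ generates $\Gamma$, we get $\theta'\equiv1\pmod\gamma$. So modulo $\varpi\gamma$ the character $\theta'$ factors through $\Gamma/\Gamma^p$, where the $g_i$ have the same image. Hence $\ov b\in W$.
\end{proof}

There are $p(p-1)^{t-1}$ lines defined over $\F_p$ and ramified at every $\ell_i$. At most $p+1$ of them lie in $W$. By Theorems \ref{one} and \ref{zero}, each of the others needs exactly one auxiliary prime.

By regularity $b_0$ spans $H^1(D_p,\F_p(\chi))$, so $(p-1)^{t-1}$ of these lines split on $D_p$. After a twist by $\chi^{-1}$ they are Fontaine--Laffaille extensions of the kind studied in \cite{BK19}. For $t\ge3$ most of them are not modular in any weight or any level supported on $\Sigma$.

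\end{document}
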